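# Stable Ricci-flat metrics with holonomy SO(7) from asymptotically conical $G_2$-manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct complete Ricci-flat 7-manifolds with Euclidean volume growth that are strictly linearly stable and have holonomy $\mathrm{SO}(7)$. Hence stability does not force special holonomy on non-collapsed Ricci-flat manifolds, even below dimension ten. The metrics are deformations of asymptotically conical $G_2$-metrics and have the same tangent cone. Their stability is decided by the sign of one invariant of the $G_2$-metric, which in our examples is a multiple of the renormalized volume. We obtain stable metrics on infinitely many simply connected manifolds. We also show that the Bryant–Salamon metric on $S^3\times\mathbb R^4$ is a limit of unstable Ricci-flat metrics.

## 1. Introduction

In [DWW05], Dai, Wang and Wei, building on [Wan91], show that a metric with a parallel spinor is linearly stable. This covers all simply connected irreducible Ricci-flat manifolds of special holonomy. It is a basic question whether, conversely, stability forces special holonomy. In this paper we give a negative answer for complete manifolds of Euclidean volume growth in dimension 7. We prove that

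1. infinitely many simply connected 7-manifolds carry strictly stable, asymptotically conical (AC) Ricci-flat metrics with holonomy $\mathrm{SO}(7)$;
2. these metrics lie arbitrarily close to $G_2$-metrics, while the analogous deformations of the Bryant–Salamon metric on $S^3\times\mathbb R^4$ are unstable.

For a Ricci-flat metric, let $L=\nabla^*\nabla-2\mathring R$ be the Lichnerowicz Laplacian on symmetric 2-tensors, and put
$$Q(h)=\int_M|\nabla h|^2-2\langle\mathring Rh,h\rangle .$$
The metric is *stable* if $Q(h)\ge0$ for all compactly supported $h$, and *unstable* otherwise. It is *strictly stable* if $Q(h)\ge c\int|\nabla h|^2$ for some $c>0$ and all such $h$. No symmetry is imposed on $h$.

Our construction is summarized by the next theorem.

**Theorem 1.1.** *Let $(M,\varphi,g_0)$ be a simply connected AC $G_2$-manifold, asymptotic with rate $-3$ to the cone over $\Sigma=(S^3\times S^3)/\Gamma$. Here $S^3\times S^3$ has its homogeneous nearly Kähler structure and $\Gamma\subset\mathrm{SU}(2)^3$ is a finite group acting freely. Suppose that*
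$$b_3(M)=1,\qquad b_4(M)=0.\tag{1.1}$$
*Let $u_0=r^2+O(r^{-1})$ solve $\operatorname{tr}\nabla^2u_0=14$, and let $S_0=\nabla^2u_0-2g_0$. Then for a unique constant $\kappa$ there is a finite limit*
$$\mathcal N=\lim_{R\to\infty}\Big(\int_{r\le R}|S_0|^2-\kappa R\Big).\tag{1.2}$$
*Moreover, there is a smooth curve $g_t$ of complete Ricci-flat metrics through $g_0$ such that, for all small $t\neq0$,*

1. *$g_t$ is AC with rate $-2$ and has the same cone as $g_0$;*
2. *$\mathrm{Hol}(g_t)=\mathrm{SO}(7)$;*
3. *$g_t$ is strictly stable if $\mathcal N>0$, and unstable if $\mathcal N<0$.*

Condition (1.1) ensures that scaling accounts for the whole null space of $Q$ at $g_0$. It holds for the Bryant–Salamon metric on $S^3\times\mathbb R^4$ [BS89], and for the manifolds $M_{m,n}$ of Foscolo, Haskins and Nordström [FHN21a], where $m,n$ are coprime positive integers. Both signs of $\mathcal N$ occur.

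**Theorem 1.2.** *We have $\mathcal N>0$ for $M_{1,1}$, and for every $M_{m,n}$ with $m/n$ sufficiently close to $1$. In particular, infinitely many diffeomorphism types of simply connected 7-manifolds carry strictly stable AC Ricci-flat metrics with holonomy $\mathrm{SO}(7)$. For the Bryant–Salamon metric on $S^3\times\mathbb R^4$ we have $\mathcal N<0$.*

Ricci-flat manifolds of Euclidean volume growth are of particular interest because they are the bubbles of non-collapsed sequences of Einstein metrics. They are also candidate singularity models for the Ricci flow, where the stable ones are expected to be the generic ones (see [HHS14]).

Earlier work in low dimensions mostly points towards a positive answer. In [Ozu26], Ozuch proves that an ALF Ricci-flat 4-manifold with a bounded Killing field is stable exactly when it is locally hyperkähler. In [HHS14], Hall, Haslhofer and Siepmann prove that Ricci-flat cones over products are unstable below dimension ten. So are, therefore, the AC metrics of Böhm [Böh99] in those dimensions. They also show that the cone over $\mathbb{CP}^2$ is stable, but this cone has no AC filling because $\mathbb{CP}^2$ does not bound. To our knowledge, no stable complete Ricci-flat metric with Euclidean volume growth and holonomy $\mathrm{SO}(n)$ was known for $n<10$.

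On a compact manifold, Ricci-flat deformations of a $G_2$-metric keep their holonomy [Wan91, AKWW19]. In [Chi19], Chi found a cohomogeneity one family of AC Ricci-flat metrics through the Bryant–Salamon metric on $\Lambda^2_-\mathbb{CP}^2$, which shows that this fails in the AC setting. The new point in Theorem 1.1 is thus part 3.

The idea of the proof is as follows. The operator $L$ of $g_0$ has a kernel element $\psi$ of order $r^{-2}$. It corresponds to a 3-form that is harmonic but not closed. Forms of this kind also appear as first order terms in the bundle constructions of [FHN21b] and [Cav24], where their differential is cancelled by the curvature of the bundle. Here nothing cancels it, so integrating $\psi$ by the implicit function theorem destroys the $G_2$-structure.

At $t=0$ the form $Q$ is coercive except in the direction $S_0$, so stability depends on a single number $\sigma_t$. By comparing the variation in $t$ with the variation by scaling, we find that $\sigma_t$ is a positive multiple of $\mathcal Nt^2$ to leading order. Following an idea of Biquard and Hein [BH23], we then express $\mathcal N$ through the renormalized volume. The metrics on $M_{m,n}$ are not explicit, but their volume can be estimated by the AM–GM inequality.

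**Scope of Theorem 1.1.** We do not treat the case $\mathcal N=0$, nor nonlinear stability under the Ricci flow. Our results say nothing about compact or ALE manifolds.

**Connections to physics.** Acharya [Ach20] conjectures that stable Ricci-flat metrics on compact simply connected manifolds have special holonomy. Seven is the internal dimension for M-theory, and Theorem 1.2 shows that the analogous statement for non-compact AC backgrounds is false at the level of linear stability. This is so even when the cone at infinity is supersymmetric.

**Organization.** Sections 2 and 3 contain the background and the linear analysis at $g_0$. Section 4 constructs $g_t$. Section 5 determines its holonomy and stability, which completes the proof of Theorem 1.1. Section 6 proves Theorem 1.2.

## 2. Preliminaries

### 2.1. Ricci-flat metrics

We write $\Delta=\operatorname{tr}\nabla^2$ on functions, $\delta^*\xi=\frac12\mathcal L_{\xi^\sharp}g$ on 1-forms, and $\mathfrak B=\delta+\frac12d\operatorname{tr}$ for the Bianchi operator. For every metric,
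$$\mathfrak B\,\mathrm{Ric}=0,\qquad 2\mathfrak B\delta^*=\nabla^*\nabla-\mathrm{Ric}.\tag{2.1}$$
At a Ricci-flat metric (see [Bes87, KS24]),
$$D\mathrm{Ric}(h)=\tfrac12Lh-\delta^*\mathfrak Bh,\qquad L\nabla^2u=-\nabla^2\Delta u,\qquad Lg=0,\qquad \operatorname{tr}Lh=-\Delta\operatorname{tr}h.\tag{2.2}$$
In particular, if $\Delta u=14$ on a Ricci-flat 7-manifold, then $\nabla^2u-2g$ is trace-free, divergence-free and annihilated by $L$.

### 2.2. $G_2$-manifolds

Let $h\cdot\varphi$ denote the action of a symmetric endomorphism $h$ on a 3-form as a derivation. If $\varphi$ is a parallel $G_2$-structure, then $h\mapsto h\cdot\varphi$ is a parallel isomorphism from trace-free tensors onto $\Lambda^3_{27}$. It satisfies $|h\cdot\varphi|^2=c_0|h|^2$ for a constant $c_0>0$, and it intertwines $L$ with the Hodge Laplacian [Wan91, DWW05]. On $\Lambda^3_1\oplus\Lambda^3_7$ the Hodge Laplacian equals $\nabla^*\nabla$. It follows from the intertwining property and (2.2) that $Q\ge0$.

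For every function $u$ and every parallel 3-form $\varphi$,
$$(\nabla^2u-2g)\cdot\varphi=\mathcal L_{\nabla u}\varphi-6\varphi,\tag{2.3}$$
so this 3-form is closed.

## 3. Asymptotic geometry

Until the end of Section 5, $M$ is as in Theorem 1.1. We extend $r$ to a positive smooth function on $M$. We write $C^{k,\alpha}_\nu$ for the weighted Hölder space of tensors with $|\nabla^jh|\le Cr^{\nu-j}$, $j\le k$. The symbol $O(r^\nu)$ includes the corresponding bounds on the derivatives in use.

### 3.1. The cone over $S^3\times S^3$

The cone $(C,g_C)$ over $\Sigma$ has holonomy $G_2$ [BS89], with $\varphi_C=r^2dr\wedge\omega+r^3\operatorname{Re}\Omega$. We regard a symmetric endomorphism of $T\Sigma$ as a tensor on $C$ that kills $\partial_r$ and has constant length along rays.

Let $V$ be the space of trace-free, divergence-free (TT) tensors $\tau$ on $\Sigma$ with $(\nabla^*\nabla-2\mathring R)\tau=-6\tau$. We give it the $L^2(\Sigma)$ inner product. For $\tau\in V$ and any $\nu$, the tensor $r^\nu\tau$ is TT on $C$.

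**Lemma 3.1.** *The only indicial roots of $L$ on $C$ in $(-4,-1)$ are $-2$ and $-3$. The corresponding solutions are $r^{-2}\tau$ and $r^{-3}\tau$ with $\tau\in V$. The space $V$ has dimension $2$, and*
$$\tau\longmapsto\beta_\tau:=(r^{-3}\tau)\cdot\varphi_C$$
*is an isomorphism onto the pull-backs of the harmonic 3-forms of $\Sigma$.*

*Proof.* Put $\xi_\pm(x)=-\frac52\pm\sqrt{\frac{25}4+x}$. By [KS24, Theorem 1.1 and its proof], TT eigentensors of $\nabla^*\nabla-2\mathring R$ on $\Sigma$ with eigenvalue $\kappa_i$ give the roots $\xi_\pm(\kappa_i)$. All other homogeneous solutions have rates among
$$\xi_\pm(\mu_i+1)\pm1,\qquad \xi_\pm(\lambda_i),\qquad \xi_\pm(\lambda_i)\pm2,\qquad -7,\,-5,\,0,\,2,$$
with independent signs. Here $\mu_i\ge5$ are the eigenvalues of $\nabla^*\nabla$ on coclosed 1-forms, and $\lambda_i\ge6$ are the nonzero eigenvalues on functions. None of these rates lies in $(-4,-1)$.

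By [Sch22, Proposition 4.3], the only negative $\kappa_i$ on $S^3\times S^3$ is $-6$, that is, Lichnerowicz eigenvalue $4$, and it has multiplicity $2$. Since $\xi_\pm(-6)=-2,-3$, this proves the first two assertions and gives $\dim V\le2$.

A harmonic 3-form $\beta$ on $\Sigma$ is primitive of type $(2,1)+(1,2)$ by [Ver11]. Hence $\beta=\tau\cdot\operatorname{Re}\Omega$ for a symmetric $\tau$ that anticommutes with $J$. Then $\tau\cdot\omega=0$, so $(r^{-3}\tau)\cdot\varphi_C=\beta$. This form is closed and coclosed on $C$, so $L(r^{-3}\tau)=0$ and $\tau\in V$. Finally $b_3(\Sigma)=2$. ∎

### 3.2. Asymptotically conical $G_2$-manifolds

We use the following standard facts about AC 7-manifolds [LM85, Loc87]; see also [FHN21b, Appendix B].

**(F1)** On every tensor bundle, $\nabla^*\nabla:C^{k+2,\alpha}_\nu\to C^{k,\alpha}_{\nu-2}$ is an isomorphism for $\nu\in(-5,0)$. Hardy's inequality $\int r^{-2}|h|^2\le C\int|\nabla h|^2$ holds for compactly supported tensors.

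**(F2)** If $\nu$ is not an indicial root, then $L:C^{k+2,\alpha}_\nu\to C^{k,\alpha}_{\nu-2}$ is Fredholm, and likewise in weighted Sobolev spaces. Its image is the annihilator of the kernel in weight $-5-\nu$. The kernel is constant between roots. Across a root the index jumps by the multiplicity, and solutions acquire the corresponding homogeneous terms in their expansion.

**(F3)** The space of closed and coclosed $L^2$ 3-forms is isomorphic to $H^3_c(M)\cong H^4(M)^*$.

Let $\mathcal H$ be the completion of the compactly supported tensors in the norm $\|\nabla h\|_{L^2}$. It contains the tensors of order $O(r^{-3})$.

Fix a cutoff $\chi$ supported on the end and equal to $1$ near infinity. Define the Banach spaces of symmetric 2-tensors
$$\mathcal X=\chi r^{-2}V\oplus\chi r^{-3}V\oplus C^{4,\alpha}_{-7/2},\qquad \mathcal Y=C^{2,\alpha}_{-11/2}.$$
Whenever a tensor has an expansion
$$h=r^{-2}A(h)+r^{-3}B(h)+O(r^{-7/2}),\qquad A(h),B(h)\in V,\tag{3.1}$$
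we use this notation for its coefficients. Put $\mathcal X_0=\{h\in\mathcal X:A(h)=0\}$. Since the leading terms are tangential and TT on $C$, every $h\in\mathcal X$ satisfies
$$\operatorname{tr}h=O(r^{-7/2}),\qquad h(\partial_r,\cdot)=O(r^{-7/2}),\qquad \mathfrak Bh=O(r^{-9/2})\tag{3.2}$$
with respect to any metric $g_C+O(r^{-2})$.

Let $L_0$ be the operator of $g_0$. It has index $0$ in the self-dual weight $-5/2$. By Lemma 3.1 and (F2), $L_0:\mathcal X\to\mathcal Y$ has index $2$ and $L_0:\mathcal X_0\to\mathcal Y$ has index $0$. Moreover,
$$h\in C^{4,\alpha}_{-3/2}\ \text{ and }\ L_0h\in\mathcal Y\quad\Longrightarrow\quad h\in\mathcal X.\tag{3.3}$$

**Lemma 3.2.** *Let $g=g_C+O(r^{-2})$ be Ricci-flat, and let $h,k$ have expansions (3.1). Then*
$$\int_M\langle Lh,k\rangle-\langle h,Lk\rangle=\langle B(h),A(k)\rangle-\langle A(h),B(k)\rangle .$$

*Proof.* The integral over $\{r\le R\}$ equals $\int_{r=R}\langle h,\nabla_nk\rangle-\langle\nabla_nh,k\rangle$, where $n$ is the outer unit normal. Insert (3.1). The products of two $r^{-2}$ terms cancel, and the mixed products give the right-hand side. The remainders and the difference $g-g_C$ contribute $O(R^{-1/2})$. ∎

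Since $\Delta r^2=14+O(r^{-3})$, (F1) provides a unique $u_0$ as in Theorem 1.1. Then $S_0=O(r^{-3})$ and $L_0S_0=0$. Also $S_0\ne0$, because a complete manifold with $\nabla^2u=2g$ is Euclidean.

**Lemma 3.3.** *The kernel of $L_0$ in weight $-5/2$ is $\mathbb RS_0$, and the kernel in weight $-7/2$ is trivial.*

*Proof.* Let $k$ be in the first kernel. By (3.3) it lies in $\mathcal X_0$. Its trace is harmonic and decays, so it vanishes. Thus $\gamma=k\cdot\varphi$ is a harmonic 3-form of order $r^{-3}$. Integrating by parts, with boundary terms $O(R^{-1})$, shows that $\gamma$ is closed and coclosed. Its cohomology class restricts to $[\beta_{B(k)}]$ on $\Sigma$.

If $B(k)=0$, then $k=O(r^{-15/4})$, since there are no roots in $(-4,-3)$. So $\gamma\in L^2$, and $\gamma=0$ by (F3) and $b_4(M)=0$. This proves the second assertion. It also shows that $k\mapsto[\gamma]\in H^3(M)\cong\mathbb R$ is injective, which proves the first. ∎

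Fix a smooth compactly supported tensor $w$ such that $\ell(h)=\int\langle h,w\rangle_{g_0}\,d\mathrm{vol}_{g_0}$ satisfies $\ell(S_0)=1$.

**Lemma 3.4.** *There is $c>0$ such that $Q_{g_0}(h)\ge c\|\nabla h\|^2_{L^2}$ for all $h\in\mathcal H$ with $\ell(h)=0$.*

*Proof.* The operator $r^2L_0$ is self-adjoint on $L^2(r^{-2}d\mathrm{vol})$, with domain the second order Sobolev space of weight $-5/2$. It is non-negative by Section 2.2 and Fredholm by (F2). Its kernel is $\mathbb RS_0$. Hence $Q_{g_0}(k)\ge c\int r^{-2}|k|^2$ for all $k\in\mathcal H$ orthogonal to $S_0$ in this space. Since the curvature is $O(r^{-2})$, we also have $Q_{g_0}(k)\ge\|\nabla k\|^2-C\int r^{-2}|k|^2$. Together these give $Q_{g_0}(k)\ge c'\|\nabla k\|^2$.

If $\ell(h)=0$, write $h=k-\ell(k)S_0$ with $k$ orthogonal to $S_0$. Then $Q_{g_0}(h)=Q_{g_0}(k)$ and $\|\nabla h\|\le C\|\nabla k\|$. ∎

## 4. New Ricci-flat metrics on AC $G_2$-manifolds

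### 4.1. Gauge fixing

We use the Bianchi gauge, as in [Biq00]. For small $h\in\mathcal X$ put $g=g_0+h$ and
$$\Psi(h)=\mathrm{Ric}(g)+\delta_g^*\mathfrak B_{g_0}h .$$
By (2.2), $D\Psi(0)=\frac12L_0$. The nonlinear terms are $O(r^{-6})$, so $\Psi$ is a smooth map from a neighbourhood of $0\in\mathcal X$ to $\mathcal Y$.

**Lemma 4.1.** *If $h\in\mathcal X$ is small and $\Psi(h)=0$, then $g$ is smooth and Ricci-flat.*

*Proof.* The equation is elliptic, so $g$ is smooth. Let $\xi=\mathfrak B_{g_0}h=O(r^{-9/2})$. Applying $\mathfrak B_g$ and using (2.1) gives $\nabla^*\nabla\xi=\mathrm{Ric}_g(\xi)$. Since $|\mathrm{Ric}_g|\le C\|h\|_{\mathcal X}\,r^{-2}$, integration by parts and Hardy's inequality give $\xi=0$. ∎

### 4.2. First order solutions

By Lemma 3.3 and (F2), $L_0$ is surjective in weight $-3/2$. By (3.3), $L_0:\mathcal X\to\mathcal Y$ is then surjective. Its kernel has dimension $2$, so it is spanned by $S_0$ and a second tensor $\psi$. Put
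$$a_1=A(\psi),\qquad b_1=B(\psi).$$
Lemma 3.3 shows that $a_1\ne0$.

**Proposition 4.2.** *The limit (1.2) exists, and $\langle a_1,b_1\rangle=\lambda^2\mathcal N$ for some $\lambda\ne0$.*

*Proof.* The trace of $\psi$ is harmonic and decays, so it vanishes. Hence $\gamma=\psi\cdot\varphi$ is harmonic. The forms $r\beta_{a_1}$ and $\beta_{b_1}$ are coclosed on $C$, so
$$\gamma=r\beta_{a_1}+\beta_{b_1}+O(r^{-7/2}),\qquad d\gamma=dr\wedge\beta_{a_1}+O(r^{-9/2}),\qquad d^*\gamma=O(r^{-9/2}).$$
The form $d^*\gamma$ is harmonic and coclosed, and integration by parts gives $dd^*\gamma=0$. A second integration by parts, with boundary term $O(R^{6-2-9/2})$, gives $d^*\gamma=0$. Therefore $d^*d\gamma=0$.

So $*d\gamma$ is a nonzero harmonic 3-form of order $r^{-3}$. Its components in $\Lambda^3_1\oplus\Lambda^3_7$ vanish by (F1). By Lemma 3.3, $*d\gamma=\lambda S_0\cdot\varphi$ with $\lambda\neq0$. Stokes' theorem now gives
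$$c_0\lambda^2\int_{r\le R}|S_0|^2=\int_{r=R}\gamma\wedge*d\gamma=\int_\Sigma(R\beta_{a_1}+\beta_{b_1})\wedge*_\Sigma\beta_{a_1}+O(R^{-1/2}).$$
The last integral equals $c_0\big(R\|a_1\|^2+\langle a_1,b_1\rangle\big)$. This proves both claims, with $\kappa=\lambda^{-2}\|a_1\|^2$. ∎

### 4.3. The implicit function theorem

The map $D\Psi(0)$ is surjective with two-dimensional kernel. By the implicit function theorem, $\Psi^{-1}(0)$ is near $0$ a smooth surface tangent to this kernel. Choosing a curve in it tangent to $\psi$ and applying Lemma 4.1, we obtain the following.

**Theorem 4.3.** *There is a smooth curve $t\mapsto g_t-g_0\in\mathcal X$, with derivative $\psi$ at $t=0$, such that each $g_t$ is a complete Ricci-flat metric. It has an expansion*
$$g_t-g_0=r^{-2}a(t)+r^{-3}b(t)+O(r^{-7/2}),$$
*where $a(t)=ta_1+t^2a_2+O(t^3)$ for some $a_2\in V$, and $b(t)=tb_1+O(t^2)$.*

This proves part 1 of Theorem 1.1.

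## 5. Properties of the new metrics

A subscript $t$ on an operator refers to $g_t$.

### 5.1. Asymptotic behaviour

We construct two elements of $\ker L_t$. One comes from scaling and the other from varying $t$.

**Lemma 5.1.** *There are functions $u_t$ with $\Delta_tu_t=14$ such that $S_t=\nabla_t^2u_t-2g_t$ converges locally uniformly to $S_0$ as $t\to0$, and*
$$A(S_t)=-2a(t),\qquad B(S_t)=B(S_0)-3b(t).$$

*Proof.* Let $h=g_t-g_0$. By (3.2) and $\nabla_0^2u_0=2g_0+O(r^{-3})$,
$$\Delta_tu_0-14=-\langle h,\nabla_0^2u_0\rangle+\langle\mathfrak B_{g_0}h,du_0\rangle+O(r^{-4})=O(r^{-7/2}).$$
The weighted norm of this function is $O(t)$. By (F1) there is a solution $u_t=u_0+O(r^{-3/2})$, and the correction has norm $O(t)$.

Using (3.2) again, $\nabla_tu_t=\nabla_0u_0+O(r^{-5/2})$, while $\nabla_0u_0=2r\partial_r+O(r^{-2})$. Since $\nabla^2u=\frac12\mathcal L_{\nabla u}g$, we get
$$S_t-S_0=\mathcal L_{r\partial_r}h-2h+O(r^{-7/2}).$$
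The operator $\mathcal L_{r\partial_r}-2$ multiplies $r^\nu\tau$ by $\nu$, and the result follows. ∎

**Lemma 5.2.** *There are tensors $T_t$, locally bounded uniformly in $t$, such that*
$$L_tT_t=0,\qquad A(T_t)=a'(t),\qquad B(T_t)=b'(t).$$

*Proof.* The tensor $\dot g_t\in\mathcal X$ solves $D\mathrm{Ric}(\dot g_t)=0$, and $\mathfrak B_t\dot g_t=O(r^{-9/2})$ by (3.2). By (F1) we can solve $\nabla^*\nabla\xi_t=-2\mathfrak B_t\dot g_t$ with $\xi_t=O(r^{-5/2})$, uniformly in $t$. Put $T_t=\dot g_t+\delta_t^*\xi_t$. It has the same coefficients as $\dot g_t$. It satisfies $D\mathrm{Ric}(T_t)=0$, and $\mathfrak B_tT_t=0$ by (2.1). Hence $L_tT_t=0$ by (2.2). ∎

**Corollary 5.3.** $2\langle B(S_0),a_2\rangle=\langle a_1,b_1\rangle$.

*Proof.* Lemma 3.2, applied to $S_t$ and $T_t$, gives
$$\langle B(S_0)-3b(t),a'(t)\rangle+2\langle a(t),b'(t)\rangle=0 .$$
Differentiate at $t=0$. ∎

### 5.2. Full holonomy

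**Theorem 5.4.** *If $a(t)\ne0$, then $\mathrm{Hol}(g_t)=\mathrm{SO}(7)$. In particular this holds for all small $t\neq0$.*

*Proof.* The blow-downs of $g_t$ converge to $g_C$ on annuli. So a parallel tensor of $g_t$ subconverges, after rescaling, to a parallel tensor on $C$ of the same algebraic type. As $C$ has holonomy $G_2$, the metric $g_t$ is irreducible and not flat. Being Ricci-flat, it is not locally symmetric. Since $M$ is simply connected, Berger's classification leaves only $G_2$ and $\mathrm{SO}(7)$.

Suppose that $g_t$ has a parallel $G_2$-structure $\varphi_t$. Its blow-downs subconverge to a nonzero parallel 3-form on $C$, hence to a nonzero multiple of $\varphi_C$. The form $S_t\cdot\varphi_t$ is closed by (2.3). By Lemma 5.1, suitable rescalings of it converge to a nonzero multiple of $(r^{-2}a(t))\cdot\varphi_C=r\beta_{a(t)}$, which must therefore be closed. But its differential is $dr\wedge\beta_{a(t)}\ne0$. ∎

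### 5.3. Stability

**Theorem 5.5.** *For small $t\ne0$, the metric $g_t$ is strictly stable if $\mathcal N>0$ and unstable if $\mathcal N<0$.*

*Proof.* Define $w_t$ by $\int\langle h,w_t\rangle_{g_t}d\mathrm{vol}_{g_t}=\ell(h)$, and consider
$$\mathcal X_0\times\mathbb R\to\mathcal Y\times\mathbb R,\qquad (z,\sigma)\mapsto\big(L_tz-\sigma w_t,\ \ell(z)\big).$$
This operator depends continuously on $t$ and has index $0$. It is injective at $t=0$. Indeed, pairing $L_0z=\sigma w$ with $S_0$ gives $\sigma=0$ by Lemma 3.2. Then $z\in\mathbb RS_0$, and $\ell(z)=0$ forces $z=0$.

Hence, for small $t$, there are unique $z_t\in\mathcal X_0$ and $\sigma_t\in\mathbb R$ with
$$L_tz_t=\sigma_tw_t,\qquad\ell(z_t)=1.$$
They are continuous in $t$, and $z_0=S_0$.

Any $h\in\mathcal H$ can be written as $h=\ell(h)z_t+h'$ with $\ell(h')=0$. The bilinear form of $Q_{g_t}$ pairs $z_t$ with any $k\in\mathcal H$ to give $\sigma_t\ell(k)$. Therefore
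$$Q_{g_t}(h)=\sigma_t\,\ell(h)^2+Q_{g_t}(h').\tag{5.1}$$
Hardy's inequality gives $|Q_{g_t}(h')-Q_{g_0}(h')|\le C|t|\,\|\nabla h'\|^2$. By Lemma 3.4, $Q_{g_t}(h')\ge\frac c2\|\nabla h'\|^2$ for small $t$. So (5.1) shows that $g_t$ is strictly stable if $\sigma_t>0$. If $\sigma_t<0$, then $Q_{g_t}(z_t)<0$, and $g_t$ is unstable because compactly supported tensors are dense in $\mathcal H$.

It remains to compute $\sigma_t$. Let $k_t=S_t+2tT_t$. Then $L_tk_t=0$ and $\ell(k_t)\to1$ as $t\to0$. The terms of order $t$ cancel in the leading coefficient:
$$A(k_t)=-2a(t)+2ta'(t)=2t^2a_2+O(t^3).$$
Lemma 3.2, applied to $z_t$ and $k_t$, gives
$$\sigma_t\,\ell(k_t)=\langle B(z_t),A(k_t)\rangle=2t^2\langle B(S_0),a_2\rangle+o(t^2).$$
By Corollary 5.3 and Proposition 4.2,
$$\sigma_t=\lambda^2\mathcal N\,t^2+o(t^2).\qquad∎$$

This completes the proof of Theorem 1.1.

## 6. New examples of stable Ricci-flat manifolds

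### 6.1. The renormalized volume

Suppose that $g_0$ has cohomogeneity one, and that on the end $r$ is the distance from the singular orbit plus a constant. Let $W(R)$ be the volume of $\{r\le R\}$. Assume that
$$W'(r)=v_0r^6+v_1r^3+v_2+O(r^{-3}),\tag{6.1}$$
with the corresponding estimate for $W''$. Then
$$W(r)=\tfrac17v_0r^7+\tfrac14v_1r^4+v_2r+\mathcal V+O(r^{-2}).$$
We call the constant $\mathcal V$ the *renormalized volume*. The next lemma adapts an argument of [BH23]. For the ALE spaces considered there, $S_0$ is square integrable, which forces $\mathcal V\le0$. Here the integral diverges and there is no automatic sign.

**Lemma 6.1.** $\mathcal N=-168\,\mathcal V$.

*Proof.* By uniqueness $u_0$ is invariant, and the divergence theorem gives $u_0'=14W/W'$. Since $S_0$ is TT, we have $\operatorname{div}(S_0(\nabla u_0))=|S_0|^2$. Hence
$$\int_{r\le R}|S_0|^2=W'u_0'(u_0''-2)=168\,W-196\,\frac{W^2W''}{W'^2},$$
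evaluated at $R$. Insert the expansions. The terms not containing $\mathcal V$ give multiples of $R^7$, $R^4$ and $R$, up to $o(1)$. Since $WW''/W'^2\to\frac67$, the constant term is $(168-196\cdot\frac{12}{7})\mathcal V=-168\,\mathcal V$. ∎

### 6.2. Infinitely many diffeomorphism types

We recall what we need from [FHN21a, Theorem C] and its proof. For coprime positive $m,n$, the manifold $M_{m,n}$ is an $\mathbb R^2$-bundle over $S^2\times S^3$. It is therefore simply connected and satisfies (1.1). It carries a cohomogeneity one AC $G_2$-structure of rate $-3$, with link $(S^3\times S^3)/\mathbb Z_{2(m+n)}$.

In terms of left-invariant coframes $e_i,e_i'$ on the two copies of $\mathrm{SU}(2)$,
$$\varphi=p\,e_{123}+q\,e'_{123}+d\big(x\,(e_1\wedge e_1'+e_2\wedge e_2')+y\,e_3\wedge e_3'\big),$$
where $x,y$ are functions of the arclength (called $a,b$ in [FHN21a]). After scaling, the following hold.

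1. We have $p=-m/n$ and $q=n/m$, and $(x,y)=(0,1)$ on the singular orbit.
2. On the principal orbits $x',y'>0$ and
$$2x'^2y'=\sqrt F,\qquad F=4x^2(y-p)(y+q)-(y^2+pq)^2 .$$
The volume of an orbit is a constant multiple of $x'^2y'$.
3. The functions $x$ and $y$ have the same expansion $\alpha_0r^3+\alpha_1+\alpha_2r^{-3}+O(r^{-6})$, with $\alpha_0>0$, and it may be differentiated.

For (3), the functions $r^{-3}x$ and $r^{-3}y$ on the AC end are series in $r^{-3}$ and $r^{-\nu_\infty}$, where $\nu_\infty=(7+\sqrt{145})/2>9$, and their difference is $O(r^{-\nu_\infty})$. In particular (6.1) holds.

**Proposition 6.2.** *If $\epsilon=4(m-n)^2/(mn)$ is sufficiently small, then $\mathcal V<0$.*

*Proof.* By (2), after dividing the volume by a positive constant, $W'=(F\,x'^2y')^{1/3}$. Put $s=(2x+y)/3$, which increases from $\frac13$ to $\infty$. By (1),
$$F=(3s-1)\,(y+1)^2(3s+1-2y)+\epsilon\,x^2y .$$
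For fixed $s$, the derivative of $(y+1)^2(3s+1-2y)$ in $y$ is $6(y+1)(s-y)$. Its maximum over $y\ge1$ is therefore attained at $y=\max(1,s)$. By AM–GM, $x^2y\le s^3$. Hence $F\le G_\epsilon(s)$, where
$$G_\epsilon(s)=\epsilon s^3+\begin{cases}4(3s-1)^2,&\frac13\le s\le1,\\ (3s-1)(s+1)^3,&s\ge1.\end{cases}$$
By AM–GM again, $x'^2y'\le s'^3$. Thus
$$W'\le G_\epsilon(s)^{1/3}\,s'.\tag{6.2}$$

For $s\ge1$ we have $G_\epsilon(s)=F(s,s)$. By (3), the two sides of (6.2) then differ by $O(r^{-3})$. It follows that
$$D(r)=\int_{1/3}^{s(r)}G_\epsilon^{1/3}\,ds-W(r)$$
has a finite limit, and this limit is non-negative by (6.2).

For large $s$, $G_\epsilon^{1/3}$ is a combination of $s^{4/3}$, $s^{1/3}$ and $s^{-2/3}$ plus $O(s^{-5/3})$. The coefficients are continuous in $\epsilon$ and the remainder is uniform for bounded $\epsilon$. Therefore
$$\int_{1/3}^sG_\epsilon^{1/3}=j_0s^{7/3}+j_1s^{4/3}+j_2s^{1/3}+J(\epsilon)+o(1),$$
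with $J$ continuous in $\epsilon$. By (3), the three powers of $s$ expand in $r^7$, $r^4$ and $r$, with no constant term. So $\lim D=J(\epsilon)-\mathcal V$, and
$$\mathcal V\le J(\epsilon).$$

Finally, a primitive of $(3s-1)^{1/3}(s+1)$ is $\frac1{21}(3s-1)^{7/3}+\frac13(3s-1)^{4/3}$. Its expansion at infinity has no constant term. Hence
$$J(0)=\int_{1/3}^14^{1/3}(3s-1)^{2/3}\,ds-\Big(\frac{2^{7/3}}{21}+\frac{2^{4/3}}3\Big)=2^{4/3}\Big(\frac25-\frac37\Big)<0 .$$
By continuity, $J(\epsilon)<0$ for small $\epsilon$. ∎

By Lemma 6.1, $\mathcal N>0$ for $M_{1,1}$ and whenever $m/n$ is close to $1$. This includes $M_{m,m+1}$ for all large $m$. These manifolds are pairwise non-diffeomorphic, since their fundamental groups at infinity have order $4m+2$.

### 6.3. The Bryant–Salamon case

The Bryant–Salamon metric on $S^3\times\mathbb R^4$ is
$$\frac{d\rho^2}{1-\rho^{-3}}+\rho^2(1-\rho^{-3})\,g_v+\rho^2g_h,\qquad\rho\ge1,$$
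where $g_v$ and $g_h$ are fixed metrics on complementary rank 3 distributions of $S^3\times S^3$ [BS89]. It satisfies the hypotheses of Theorem 1.1 with $\Gamma$ trivial. Up to a positive factor,
$$W=\int_1^\rho(\rho^6-\rho^3)\,d\rho=\frac{\rho^7}7-\frac{\rho^4}4+\frac3{28}.$$
For the arclength $r$ normalized by $\rho-r\to0$, the ratio $\rho/r$ is a power series in $r^{-3}$. So (6.1) holds, and the first two terms above contribute no constant. Thus $\mathcal V>0$, and $\mathcal N<0$ by Lemma 6.1. This completes the proof of Theorem 1.2. ∎
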